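\documentclass[12pt]{article}
\usepackage{amsfonts}
\usepackage{amsmath}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title{On the existence of waveless ships in two dimensions\\
(the case of low speed)}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
A semi-infinite two-dimensional hull in a steady stream of deep water normally produces a train of waves. We prove that waveless hulls exist for the exact nonlinear equations, with the free surface attached at a stagnation point: at every sufficiently low speed there is a vertical stern with a chamfer of about $60^\circ$ behind which the surface is strictly monotone. We also prove that this is impossible at low speed for a hull with a single corner and a face steeper than $60^\circ$, as conjectured by Vanden-Broeck and Tuck. Both proofs rest on a reflection across the free surface.
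\end{abstract}

\section{Introduction}

The simplest nonlinear model of a blunt ship is a semi-infinite two-dimensional body of constant draft in a steady potential flow under gravity \cite{dt}, \cite{vt}, \cite{vst}. At low speed the free surface meets the hull at a stagnation point. A long-standing question about this model is whether some shape of the stern makes no waves. Since the flow is reversible, this is also the question of whether some bow can advance into calm water without a splash.

In this paper we answer the question affirmatively, with a polygonal hull that has two corners, and we show that one corner is not enough. Our main tool is the following reflection principle.

\begin{theorem}\label{lewy} {\rm (H.~Lewy \cite{lewy}.)}
Away from stagnation points, a smooth free surface of a steady plane potential flow under gravity is real-analytic, and the flow continues analytically across it.
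\end{theorem}

This continuation is not given by a point-to-point rule. Let $f$ be the complex velocity, and let $S(z)$ be the Schwarz function of the surface \cite{davis}, so that $S(z)=\bar z$ on it. With the origin at the stagnation level, Bernoulli's law takes the form
\begin{equation}\label{schwarz}
ig\,\bigl(z-S(z)\bigr)S'(z)=f(z)^2 .
\end{equation}
Thus the reflected point is found by solving a differential equation along a path, and it may depend on the path. We shall see that a flow is waveless when the solution of \eqref{schwarz} that comes from the point of attachment agrees with the one that comes from infinity.

On the basis of computations with divergent low-speed series, J.-M.~Vanden-Broeck and E.O.~Tuck \cite{vt} conjectured in 1977 that a hull with one corner always makes waves. Numerical candidates for waveless bulbous hulls were proposed in \cite{tv} and \cite{mad}. The later computations of Farrow and Tuck \cite{ft} indicated small waves rather than none, and left the question open. The closest works to ours are those of Trinh, Chapman and Vanden-Broeck \cite{tcv} and of Trinh and Chapman \cite{tc}. The first confirms the conjecture at low speed by formal exponential asymptotics. The second finds, by the same method, the wave made by each corner of a polygonal hull, and examines whether such waves can cancel for a given hull as the speed tends to zero. To our knowledge, neither the conjecture nor the existence of a waveless hull with this type of attachment has been proved.

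The attribution of an exponentially small wave to each corner, and the divergent series that describes the flow near a corner, come from \cite{cv}, \cite{tcv}, \cite{tc}; see also \cite{ks}. The device of solving a relaxed free boundary problem first, and then removing an exponentially small defect by a choice of parameters, was used for viscous fingers by Xie and Tanveer \cite{xt}.

The paper is arranged as follows. Section \ref{sec2} contains the equations and a lemma on the reflected equation. The two theorems are stated in Section \ref{sec3} and proved in Sections \ref{sec4} and \ref{sec5}. In Section \ref{sec6} we discuss their consequences and their limits.

\section{Preliminaries}\label{sec2}

We use the formulation of \cite{tcv}, with the fluid occupying the lower half-plane of the complex potential $w$. The half-line $w=\phi>0$ is the free surface, the negative half-line is the hull, and $w=0$ is the point of attachment. We write
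$$
f=\frac{dw}{dz}=qe^{-i\theta}=e^{\Omega},
$$
where $q$ is the speed and $\theta$ is the direction of the flow. From now on a prime denotes $d/dw$, and $C$, $c$ are positive constants that may change from line to line.

Let the hull have a horizontal bottom and $N$ corners, located at $w=-a_j$, $0<a_1<\dots<a_N=1$, where it turns through the angles $\pi\sigma_j>0$. The side that reaches the free surface is called the face. Its inclination is $\pi\sigma$, where $\sigma=\sum\sigma_j<1$. If the free surface is replaced by a rigid horizontal wall, the velocity is
\begin{equation}\label{f0}
f_0(w)=e^{\Omega_0(w)}=\prod_{j=1}^N\Bigl(\frac{w}{w+a_j}\Bigr)^{\sigma_j},
\end{equation}
with $\Omega_0$ real for $w>0$. The speed at infinity is $1$, and gravity equals $1/\eps$. The number $\eps$ plays the role of the square of the Froude number.

By a {\it flow} we mean a function $\Omega$, holomorphic for $\im w<0$ and continuous up to the real axis except at $0$ and the $-a_j$, with the following properties. The function $\im\Omega$ is bounded and equals $\im\Omega_0$ on the hull; $\Omega\to0$ as $w\to\infty$; $q(\phi)\to0$ as $\phi\to0+$; and
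\begin{equation}\label{bern}
\eps q^2q'+\sin\theta=0,\qquad \phi>0 .
\end{equation}
The physical plane is recovered from $z=\int_0^w dw/f$, and \eqref{bern} says that the height of the surface is $-\eps q^2/2$. A flow is {\it waveless} if this height is monotone for all small $\phi$ and for all large $\phi$. This includes every surface with finitely many crests and troughs.

Put $\Omega_1=\Omega-\Omega_0$. Its imaginary part is bounded and vanishes on the hull, so $\Omega_1$ extends to $\mathbb C\setminus[0,\infty)$. If $|\theta|\le\delta$ on the surface, then
\begin{equation}\label{grad}
|\im\Omega_1|\le\delta,\qquad |\Omega_1'(w)|\le \frac{C\delta}{\dist(w,[0,\infty))}.
\end{equation}
For a waveless flow with $\delta\le\pi/2$, equation \eqref{bern} shows that $\theta$ is integrable. Hence
\begin{equation}\label{cauchy}
\Omega_1(w)=\frac1\pi\int_0^\infty\frac{\theta(s)\,ds}{s-w}.
\end{equation}

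By \eqref{bern}, the function $D=q^2$ satisfies on the surface
\begin{equation}\label{D}
\eps D'=i\Bigl(\frac1f-\frac fD\Bigr).
\end{equation}
This is \eqref{schwarz} with $D=i(z-S)/\eps$, and it makes sense throughout the fluid. Introduce
\begin{equation}\label{vars}
\zeta=\int_1^w\frac{dw}{f_0^3},\qquad P=\frac D{f^2},\qquad \lambda=e^{-3\Omega_1},\qquad h=\eps f^3\Omega' .
\end{equation}
Then \eqref{D} becomes the {\it reflected equation}
\begin{equation}\label{P}
\frac{dP}{d\zeta}=\frac{\lambda}{\eps}\Bigl[\,i\Bigl(1-\frac1P\Bigr)-2hP\Bigr].
\end{equation}
For a flow, $P=e^{2i\theta}$ is a solution on the surface. The difference $d=P-\widetilde P$ of any two solutions satisfies
\begin{equation}\label{diff}
\frac{d}{d\zeta}\,d=\frac{\lambda}{\eps}\Bigl[\frac{i}{P\widetilde P}-2h\Bigr]d .
\end{equation}

\begin{remark}\label{polygon}
Let $\sigma>1/3$. The function $\zeta(w)$ is a Schwarz--Christoffel map onto a polygon that overlaps itself. The free surface goes onto the real axis. Since $\zeta=w+3(\sum\sigma_ja_j)\log w+\mathrm{const}+o(1)$ at infinity, with a real constant, the bottom goes onto a horizontal ray at depth $3\pi\sum\sigma_ja_j$. Put $\zeta_j=\zeta(-a_j)$. The angle of the polygon at $\zeta_j$ is $(1+3\sigma_j)\pi$.

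If $N=1$, the polygon is the sector $-\pi<\arg(\zeta-\zeta_1)<3\pi\sigma$, with the half-plane $\im\zeta\ge0$ removed from its part $0<\arg(\zeta-\zeta_1)<\pi$.

If $N=2$, $\sigma=1/2$ and $\sigma_2$ is close to $1/3$, the face goes onto the vertical ray below $\zeta_1$, and the next side onto the nearly horizontal segment $[\zeta_1,\zeta_2]$, with $\zeta_2$ on the right. The sheet adjacent to the real axis contains all points of the lower half-plane that are not on or directly beneath this segment.

We always work on the sheet adjacent to the real axis. Its left end corresponds to $w=0$ and its right end to $w=\infty$.
\end{remark}

We shall solve \eqref{P} by integrating upwards. Fix a small angle $\alpha>0$, and call a directed line {\it ascending} if $\im(\lambda\,d\zeta)\ge\sin(\alpha/4)\,|\lambda\,d\zeta|$ along it.

\begin{lemma}\label{slow}
There are $\eta_0,c_0,C_0>0$, depending only on $\alpha$ and with $C_0\eta_0<1/10$, such that the following holds. Let $\lambda\neq0$ and $h$ be continuous on a convex set $U$ and holomorphic inside it, with $|h|\le\eta_0$. Suppose that each $\zeta\in U$ is the end of an ascending path $\Gamma_\zeta\subset U$, and that these paths are either segments issuing from one point, or parallel rays on which $\int|\lambda\,d\zeta|=\infty$. Then \eqref{P} has a solution on $U$, holomorphic inside, such that
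\begin{equation}\label{slowest}
|P(\zeta)-1|\le C_0\sup_{t\in\Gamma_\zeta}e^{-c_0\tau(t)}|h(t)|,\qquad \tau(t)=\frac1\eps\int_t^\zeta|\lambda\,d\zeta| .
\end{equation}
Two solutions that satisfy $|P-1|\le C_0\eta_0$ on one such ray coincide on it.
\end{lemma}
{\bf Proof: } Put $P=1+p$ and $c_0=\frac12\sin(\alpha/4)$, and consider the equation
$$
p(\zeta)=-\int_{\Gamma_\zeta}\exp\Bigl(\frac i\eps\int_t^\zeta\lambda\,d\zeta\Bigr)\Bigl[\frac{ip^2}{1+p}+2h(1+p)\Bigr](t)\,\frac{\lambda(t)\,dt}{\eps}.
$$
The exponential is bounded by $e^{-2c_0\tau}$, and $|\lambda\,dt|/\eps=|d\tau|$. For small $\eta_0$ the right side is therefore a contraction on the holomorphic functions with $|p|\le 3\eta_0/c_0$. Its fixed point solves \eqref{P}.

Let $M$ and $H$ be the suprema of $e^{-c_0\tau}|p|$ and $e^{-c_0\tau}|h|$ on $\Gamma_\zeta$. The integral equation at the points of $\Gamma_\zeta$ gives $c_0M\le C\eta_0M+3H$. This is \eqref{slowest}, with $C_0=6/c_0$, when $\eta_0$ is small. Finally, by \eqref{diff}, a nonzero difference of two solutions close to $1$ grows at least like $e^{c_0\tau}$ down the ray, so it cannot be bounded. \hfill$\square$

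\section{The main results}\label{sec3}

Consider first hulls with
\begin{equation}\label{chamfer}
N=2,\qquad a_1=a,\qquad \sigma_1+\sigma_2=\tfrac12 .
\end{equation}
Such a hull has a vertical face, joined to the bottom by a chamfer of inclination $\pi\sigma_2$. Put
$$
m(r)=r^{1/2}(1+r)^{-5/2}.
$$

\begin{theorem}\label{exist}
Let $0<a_0<1$. There are $\eps_0,C>0$ such that for every $0<\eps<\eps_0$ some hull \eqref{chamfer} with
$$
|a-a_0|+|\sigma_2-\tfrac13|\le C\sqrt\eps
$$
admits a waveless flow. The map $z(w)$ is one-to-one, and the free surface is real-analytic and strictly monotone:
\begin{equation}\label{slope}
C^{-1}\eps\, m(\phi)\le-\theta(\phi)\le C\eps\, m(\phi),\qquad 0<\phi<\infty .
\end{equation}
\end{theorem}

\begin{theorem}\label{nonexist}
Let $N=1$ and $1/3<\sigma<1$. There are $\eps_0,\delta_0>0$, depending only on $\sigma$, such that for $0<\eps<\eps_0$:

(i) there is no waveless flow with $|\theta|\le\delta_0$ on the free surface;

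(ii) there is no flow whose free surface is a monotone graph, that is, with $-\pi/2\le\theta\le0$ on it.
\end{theorem}

\section{Proof of Theorem \ref{exist}}\label{sec4}

\subsection{Sketch of the proof}

We start with a trial hull and a trial slope $\theta$, which determine $f$. Lemma \ref{slow} gives three solutions of the reflected equation. They come from the left of the corners, from between them, and from their right. Two neighboring solutions differ by an exponentially small term that is never zero. Tilting the chamfer changes the relative size of the two terms, and lengthening it changes their relative phase.

From the outer solutions we build a new slope, and from the two differences a new hull. This map has a fixed point, at which the differences cancel. An energy estimate then shows that the fixed point satisfies Bernoulli's law exactly.

\subsection{The reflected solutions}\label{sec42}

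For a hull \eqref{chamfer},
$$
\Delta:=\zeta_2-\zeta_1=e^{3\pi i(\sigma_2-1/3)}\int_a^1 s^{-3/2}(s-a)^{3\sigma_1}(1-s)^{3\sigma_2}\,ds .
$$
The integral has a negative derivative in $a$. Hence $(a,\sigma_2)\mapsto\Delta$ is a diffeomorphism near $(a_0,1/3)$, where it takes a value $\Delta_0>0$. We label the hulls by the points of the disc
$$
\mathcal B=\{\Delta\in\mathbb C:\ |\Delta-\Delta_0|\le\eps^{1/4}\}.
$$

Let $K$ be a large constant, to be fixed below. In the half-plane $\im\zeta\le0$ define the convex sets
\begin{equation}\label{domains}
\begin{aligned}
U_L&=\{\im(\zeta-\zeta_1)>K\eps+\tan\alpha\,\re(\zeta-\zeta_1)\},\\
U_R&=\{\im(\zeta-\zeta_N)>K\eps-\tan\alpha\,\re(\zeta-\zeta_N)\}.
\end{aligned}
\end{equation}
Take also the sector with vertex $\frac12(\zeta_1+\zeta_2-i\Delta_0\tan\alpha)$ whose sides pass through $\zeta_1$ and $\zeta_2$. Translate it by $iK\eps$, and let $U_M$ be the part of the result in $\im\zeta\le0$.

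By Remark \ref{polygon}, $w(\zeta)$ is defined on $U_L$ and $U_R$. For small $\alpha$ it extends to $U_M$ by reflection across $[\zeta_1,\zeta_2]$, and we continue $f_0$ across $(-1,-a)$ accordingly. We fix $\alpha$ so small that the interval $\zeta([1/3,3])$, which contains $0$, lies in all three sets for all small $\eps$.

We have $\zeta\sim-cw^{-1/2}$ at $0$ and $\zeta\sim w$ at infinity. We can therefore fix $\kappa>0$ such that, of the sector
$$
\Sigma=\{-2\kappa\le\arg w\le0\},
$$
the part $|w|\le2$ is mapped into $U_L$ and the part $|w|\ge1/2$ into $U_R$, both staying at a fixed distance from the corners.

Let $\mathcal K$ be the set of functions $\theta$ that are holomorphic for $|\arg w|<\kappa/2$, real for $w>0$, and satisfy $|\theta(w)|\le\sqrt\eps\,m(|w|)$. It is convex, and compact for locally uniform convergence.

Given $(\theta,\Delta)\in\mathcal K\times\mathcal B$, define $\Omega_1$ by \eqref{cauchy}, and put $\Omega=\Omega_0+\Omega_1$, $f=e^\Omega$. Then $\im\Omega=-\theta$ on the surface. Turning the path in \eqref{cauchy} to the ray $\arg s=\kappa/4$, we get
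\begin{equation}\label{om1}
|\Omega_1(w)|+|w\,\Omega_1'(w)|\le\frac{C\sqrt\eps}{1+|w|}
\end{equation}
for $\im w\le0$, and by symmetry across the hull as well. Thus $\Omega$ has every property of a flow except \eqref{bern}.

By \eqref{om1}, $\lambda=1+O(\sqrt\eps)$. Near a corner, $\zeta-\zeta_j$ is $(w+a_j)^{1+3\sigma_j}$ times a nonvanishing holomorphic function. Hence
\begin{equation}\label{pole}
(\zeta-\zeta_j)\frac{\lambda h}{\eps}=(\zeta-\zeta_j)\frac{d\Omega}{d\zeta}\longrightarrow-\gamma_j\quad(\zeta\to\zeta_j),\qquad\gamma_j=\frac{\sigma_j}{1+3\sigma_j},
\end{equation}
uniformly in the data. With $\rho=\dist(\zeta,\{\zeta_1,\zeta_2\})$, formulas \eqref{f0}, \eqref{om1} and \eqref{pole} give
\begin{equation}\label{hbound}
|h|\le\frac{C\eps}{\rho}\ \text{ on }U_L\cup U_M,\qquad |h|\le\frac{C\eps}{\rho(1+\rho)}\ \text{ on }U_R ,
\end{equation}
with $C$ independent of $K$. Since $\rho\ge K\eps/2$ on these sets, we can fix $K$ so that $|h|\le\eta_0$ on them and $K\eta_0>2$.

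Now apply Lemma \ref{slow}. On $U_L$ use rays of direction $e^{i\alpha}$, on $U_R$ rays of direction $e^{i(\pi-\alpha)}$, and on $U_M$ segments from the vertex. We obtain solutions $P_L$, $P_R$ and $P_M$, the last being equal to $1$ at the vertex. On $\Gamma_\zeta$ we have $\rho(\zeta)\le C(1+\tau(t))\rho(t)$. So \eqref{slowest} shows that $|P-1|$ also obeys the bounds \eqref{hbound}. In particular,
\begin{equation}\label{Pbound}
|P_L-1|,\ |P_R-1|\le C\eps\,m(|w|)
\end{equation}
on the respective parts of $\Sigma$.

For fixed $\eps$, the three solutions depend continuously on $(\theta,\Delta)$. Indeed, the coefficients of \eqref{P} do, the solutions form normal families, and each is determined uniquely by its bound on the rays or by its value at the vertex.

\subsection{The jump at a corner}

Put $Z=(\zeta-\zeta_j)/\eps$ and let $\eps\to0$. By \eqref{pole}, equation \eqref{P} tends to
\begin{equation}\label{inner}
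\frac{dP}{dZ}=i\Bigl(1-\frac1P\Bigr)+\frac{2\gamma}{Z}P,\qquad \gamma=\lim\gamma_j\in(0,1).
\end{equation}
The two sets adjacent to the corner tend to the half-planes
$$
H_\pm=\{\im Z>K\pm\tan\alpha\,\re Z\}.
$$
By Lemma \ref{slow}, with $\eps=\lambda=1$ and $h=-\gamma/Z$, equation \eqref{inner} has exactly one solution $P_\pm$ on $H_\pm$ with $|P_\pm-1|\le C_0\eta_0$.

\begin{lemma}\label{jump}
$P_+(2iK)\neq P_-(2iK)$.
\end{lemma}
{\bf Proof: } Otherwise $P_+$ and $P_-$ form a single solution $P$ on $H_+\cup H_-$. Lemma \ref{slow}, with vertical rays, gives a third solution on the half-plane $\im Z<-K$. The intersection of this half-plane with $H_+$ is convex and contains ascending rays, so the third solution equals $P$ there. The same holds for $H_-$.

Thus $P$ extends to a single-valued bounded solution outside a compact set. It is then holomorphic at infinity, and $P=\sum p_ns^{-n}$ for large $s=-iZ$. In this variable \eqref{inner} reads
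$$
P=1+\frac{2\gamma}{s}P^2-\frac12\frac{d}{ds}P^2 .
$$
Therefore
$$
p_0=1,\qquad p_n=\Bigl(2\gamma+\frac{n-1}2\Bigr)\sum_{k=0}^{n-1}p_kp_{n-1-k}.
$$
All $p_n$ are positive, and $p_n\ge(n-1)p_{n-1}$ for $n\ge2$. The series diverges, which is a contradiction. \hfill$\square$

\medskip
Put $d_1=P_L-P_M$ and $d_2=P_M-P_R$.

\begin{lemma}\label{transport}
For small $\eps$ there are continuous functions $r_1,r_2$ on $\mathcal K\times\mathcal B$ such that
\begin{equation}\label{dj}
d_j(0)=\exp\Bigl(-\frac{i\zeta_j}{\eps}+r_j\Bigr),\qquad |r_j|\le C\eps^{-1/2}.
\end{equation}
\end{lemma}
{\bf Proof: } Let $\eps\to0$, with any choice of $(\theta,\Delta)$. By Montel's theorem and the uniqueness of $P_\pm$, the two solutions $P$, $\widetilde P$ that make up $d_j$ converge to $P_+$ and $P_-$ in the variable $Z$. So $d_j(\zeta_j+2iK\eps)$ tends to a nonzero limit, uniformly in $(\theta,\Delta)$. For small $\eps$ it therefore has a bounded continuous logarithm.

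Integrate \eqref{diff} along the segment from $\zeta_j+2iK\eps$ to $0$, which lies in both convex sets. This gives the formula in \eqref{dj}, with
$$
r_j=\log d_j(\zeta_j+2iK\eps)+2K+\frac1\eps\int_{\zeta_j+2iK\eps}^0\Bigl[i\Bigl(\frac{\lambda}{P\widetilde P}-1\Bigr)-2\lambda h\Bigr]d\zeta .
$$
The integrand is $O(\sqrt\eps+\eps/\rho)$, and $\int|d\zeta|/\rho=O(\log(1/\eps))$. \hfill$\square$

\subsection{The choice of the hull and of the surface}

Fix an integer $n$ with $|(2n+1)\pi\eps-\Delta_0|\le\pi\eps$, and put
\begin{equation}\label{newD}
\Delta^*=(2n+1)\pi\eps+i\eps(r_1-r_2).
\end{equation}
Then $|\Delta^*-\Delta_0|\le C\sqrt\eps$, so $\Delta^*\in\mathcal B$. If $\Delta^*=\Delta$, then \eqref{dj} gives $d_1(0)+d_2(0)=0$, that is, $P_L(0)=P_R(0)$.

To define the new slope, let $\Lambda$ be the ray $\arg w=-\kappa$, directed outwards. On it let $P$ stand for $P_L$ when $|w|\le1$ and for $P_R$ when $|w|>1$. Put
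\begin{equation}\label{Psi}
T(w)=\frac1{4\pi i}\int_\Lambda\frac{\log P(t)}{t-w}\,dt,\qquad \Psi(w)=\Omega_0(w)+T(w)+\overline{T(\bar w)} .
\end{equation}
The function $\Psi$ is holomorphic for $|\arg w|<\kappa$ and real for $w>0$. By \eqref{Pbound},
$$
|T|+|wT'|\le\frac{C\eps}{1+|w|},\qquad |\arg w|\le\frac\kappa2 .
$$
Also
$$
\Omega_0'=\frac{\sigma_1a}{w(w+a)}+\frac{\sigma_2}{w(w+1)}.
$$
Hence, in the same sector,
\begin{equation}\label{Psiest}
e^{3\Psi}=f_0^3\,(1+O(\eps)),\qquad \Psi'=\Omega_0'\,(1+O(\eps)),\qquad |e^{3\Psi}\Psi'|\asymp m(|w|).
\end{equation}
We define
\begin{equation}\label{newth}
\theta^*=-\arcsin\bigl(\eps e^{3\Psi}\Psi'\bigr).
\end{equation}
Then $|\theta^*|\le C\eps\,m$, so $\theta^*\in\mathcal K$. Moreover, $\theta^*$ satisfies \eqref{slope}.

The map $(\theta,\Delta)\mapsto(\theta^*,\Delta^*)$ of $\mathcal K\times\mathcal B$ into itself is continuous, by Lemma \ref{transport} and dominated convergence in \eqref{Psi}. By the Schauder--Tychonoff theorem it has a fixed point, which we consider from now on.

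\subsection{Verification of Bernoulli's law}

At the fixed point, $P_L$ and $P_R$ solve the same equation and agree at $0$. They form one solution $P$ on $\Sigma$, which satisfies \eqref{Pbound}. Since now $|\theta|\le C\eps\, m$, estimate \eqref{om1} holds with $\eps$ in place of $\sqrt\eps$. For $-\kappa<\arg w\le0$ put
$$
\vartheta=\frac1{2i}\log P,\qquad V=\Omega+i\vartheta,\qquad \Phi=V-\Psi .
$$
Then $D=e^{2V}$, and equations \eqref{D} and \eqref{newth} become
\begin{equation}\label{two}
\eps e^{3V}V'=-\sin\vartheta,\qquad \eps e^{3\Psi}\Psi'=-\sin\theta .
\end{equation}

\begin{lemma}\label{zero}
For small $\eps$, $\Phi\equiv0$.
\end{lemma}
{\bf Proof: } We have $\Phi=\Omega_1+\frac12\log P-T(w)-\overline{T(\bar w)}$. The jump of $T$ across $\Lambda$ is $\frac12\log P$. So $\Phi$ continues to the rest of the lower half-plane as $\Omega_1-T(w)-\overline{T(\bar w)}$, and this function is real on the negative axis. In the whole half-plane,
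\begin{equation}\label{Phib}
|\Phi|\le\frac{C\eps}{1+|w|},\qquad |\Phi'|\le\frac{C}{|w|(1+|w|)} .
\end{equation}
Near $\Lambda$ the first bound is obtained by turning the path in \eqref{Psi} within $\Sigma$. The second follows from \eqref{two} near the positive axis, and from Cauchy's estimate elsewhere.

On the surface put $G=\im\Phi=\re\vartheta-\theta$. Then $G=O(\eps m)$, and
\begin{equation}\label{PhiG}
\Phi(w)=-\frac1\pi\int_0^\infty\frac{G(s)\,ds}{s-w}.
\end{equation}
Let $\ell=\eps e^{3\Psi}$, so that $\ell\asymp\eps\phi^{3/2}(1+\phi)^{-3/2}$. Subtracting the equations \eqref{two} gives
$$
\vartheta-\theta=-\bigl(1+O(\eps^2)\bigr)\,\ell\,\bigl[e^{3\Phi}\Phi'+(e^{3\Phi}-1)\Psi'\bigr].
$$
Taking real parts, we obtain
\begin{equation}\label{Geq}
|G+\ell\re\Phi'|\le C\eps\,\ell\,|\Phi'|+C\ell\,\Psi'\,|\Phi| .
\end{equation}

The integrals below are over $(0,\infty)$. The quantities
$$
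I=\int\frac{G^2}{\ell}\,d\phi,\qquad J=\int\ell\,(\re\Phi')^2d\phi
$$
are finite, and $\int G^2\phi^{-1/2}d\phi\le C\eps I$. We use three facts.

First, $\re\Phi'$ is the outer normal derivative of $\im\Phi$. The function $\im\Phi$ vanishes on the hull and tends to zero at $0$ and at infinity. By Green's formula and \eqref{Phib},
\begin{equation}\label{e1}
\int G\re\Phi'\,d\phi=\iint_{\im w<0}|\Phi'|^2\ge0 .
\end{equation}

Second, $\ell\,\Psi'^2\le C\eps\phi^{-1/2}$, and the Hilbert transform is bounded on $L^2$ with the weight $|\phi|^{-1/2}$ \cite{hl}. By \eqref{PhiG},
\begin{equation}\label{e2}
\int\ell\,\Psi'^2|\Phi|^2d\phi\le C\eps\int G^2\phi^{-1/2}d\phi\le C\eps^2I .
\end{equation}

Third, by \eqref{Phib} the integral of $f_0^3\Phi'^2$ over the positive axis can be moved to the ray $w=-ir$. There $|f_0|^3\le Cr^{3/2}$, and
$$
r|\Phi'(-ir)|\le C\int\frac{r\,|G(s)|}{(r+s)^2}\,ds .
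$$
This homogeneous kernel is bounded on $L^2$ with the weight $s^{-1/2}$, because $\int s^{-1/4}(1+s)^{-2}ds<\infty$. Taking real parts, we get
$$
\Bigl|\int\eps f_0^3\bigl[(\re\Phi')^2-(\im\Phi')^2\bigr]d\phi\Bigr|\le C\eps\int G^2\phi^{-1/2}d\phi\le C\eps^2I .
$$
Since $\ell\asymp\eps f_0^3$, it follows that
\begin{equation}\label{e3}
\int\ell\,|\Phi'|^2d\phi\le C(I+J).
\end{equation}

Now square \eqref{Geq}, divide by $\ell$ and integrate. By \eqref{e1}--\eqref{e3},
$$
I+J\le\int\frac{(G+\ell\re\Phi')^2}{\ell}\,d\phi\le C\eps^2(I+J).
$$
For small $\eps$ this forces $G=0$, and then $\Phi=0$ by \eqref{PhiG}. \hfill$\square$

\medskip
Thus $V=\Psi$, and \eqref{two} gives $\vartheta=\theta$. On the surface $\Omega=\Psi-i\theta$, that is, $q=e^\Psi$. The second equation in \eqref{two} is now exactly \eqref{bern}. Hence $\Omega$ is a flow. Its surface is analytic and satisfies \eqref{slope}, and $|\Delta-\Delta_0|\le C\sqrt\eps$ gives the bound on $a$ and $\sigma_2$.

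Finally, the maximum principle gives $-C\eps\le\arg z'(w)\le\pi/2$. So $\re(e^{-i\pi/4}z')>0$ in the lower half-plane, and integration along segments shows that $z$ is one-to-one. Theorem \ref{exist} is proved.

\section{Proof of Theorem \ref{nonexist}}\label{sec5}

Now $N=1$. We fix a small $\alpha<(3\sigma-1)\pi$ and define $U_L$, $U_R$ by \eqref{domains}. By Remark \ref{polygon}, both sets lie in the image of the fluid and its surface. For a flow we put $\ell=\eps q^3$, so that \eqref{bern} reads
\begin{equation}\label{ell}
\ell'=-3\sin\theta,\qquad (\log q)'=-\frac{\sin\theta}{\ell}.
\end{equation}
Until Section \ref{sec54} the flow is waveless and $|\theta|\le\delta$ on the surface, where $\delta$ is small in terms of $\sigma$ and $\alpha$. By \eqref{grad}, $|\arg\lambda|\le3\delta$, so the rays used in Section \ref{sec42} are ascending. Far down these rays $|\lambda|\ge c|\zeta|^{-C\delta}$, so $\int|\lambda\,d\zeta|=\infty$.

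\subsection{An estimate near the surface}

Let $\phi>0$ and $r=\min(\ell(\phi),\phi)/10$. If $|\theta|\le\delta'\le\pi$ in the half-disc $|w-\phi|<r$, $\im w\le0$, then
\begin{equation}\label{local}
|\Omega'|\le C\delta'/r\qquad\text{for } |w-\phi|<r/2,\ \im w\le0 .
\end{equation}
Indeed, by \eqref{ell} the harmonic function $\theta$ has normal derivative $\sin\theta/\ell$ on the diameter. After the half-disc is scaled to unit size, the coefficient $r/\ell$ is bounded and Lipschitz, with absolute constants. The estimates for the Neumann problem bound $\theta$ by $C\delta'$, first in $C^{1/2}$ and then in $C^{1,1/2}$, on smaller half-discs. This argument applies to every flow.

\begin{lemma}\label{hsmall}
If $\eps|f(\phi-i\phi)|^3\le C_1\delta\phi$, then $|h(\phi-iy)|\le C\delta$ for $0\le y\le\phi$, where $C$ depends on $C_1$.
\end{lemma}
{\bf Proof: } By \eqref{grad}, and by \eqref{local} with $\delta'=\delta+Cr/\phi$,
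\begin{equation}\label{vert}
|\Omega'(\phi-iy)|\le C\Bigl(\frac{\delta}{y+r}+\frac1\phi\Bigr).
\end{equation}
Hence $\eps|f(\phi-iy)|^3$ and $\ell=\ell(\phi)$ differ by a factor of at most $C(1+y/r)^{C\delta}$. For $y=\phi$ this gives $\ell\le C\delta\phi\,(\phi/r)^{C\delta}$. As $\delta$ is small, it follows that $\ell<\phi$. So $r=\ell/10$, and $\ell/\phi\le(C\delta)^{1/(1+C\delta)}\le C\delta$. Multiplying \eqref{vert} by $C\ell(1+y/r)^{C\delta}$ proves the lemma. \hfill$\square$

\subsection{The reflected solution of a waveless flow}

\begin{lemma}\label{ident}
Let $P$ solve the reflected equation on the surface, with $|P-1|\le1/10$, either for all small $\phi$ or for all large $\phi$. In the second case suppose that $P\to1$ as $\phi\to\infty$. Then $P=e^{2i\theta}$.
\end{lemma}
{\bf Proof: } Both $q^2$ and $f^2P$ solve \eqref{D}. Put $v=1-f^2P/q^2=1-Pe^{-2i\theta}$. Then $|v|<1/2$, and
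$$
v'=\frac{if}{\eps q^4}\,\frac{v}{1-v}-\frac{2q'}{q}\,v .
$$
Suppose that $v$ is not identically zero, so that it never vanishes. By \eqref{bern}, $\re(if/\eps q^4)=-q'/q$. Therefore
\begin{equation}\label{action}
\bigl(\log|ve^{-v}|\bigr)'=-(3-2\re v)\,(\log q)' .
\end{equation}
As $\phi\to0$, $\log q$ tends monotonically to $-\infty$, and \eqref{action} makes $v$ unbounded. As $\phi\to\infty$, $\log q$ tends monotonically to $0$, and \eqref{action} keeps $v$ away from zero, whereas $v\to0$. In both cases we have a contradiction. \hfill$\square$

\medskip
Note that $h\to0$ as $w\to\infty$. This follows from $\Omega\to0$, by \eqref{local} near the surface and by Cauchy's estimate elsewhere. By \eqref{slowest}, a solution given by Lemma \ref{slow} on $U_R$, or on a translate of $U_R$ to the right, tends to $1$ as $\phi\to\infty$. It therefore equals $e^{2i\theta}$ on the surface.

\begin{lemma}\label{normal}
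If $\eps<\delta$, then $|\Omega_1(-1)|\le C\delta$.
\end{lemma}
{\bf Proof: } Put $\mu(R)=\eps e^{3\Omega_1(-R)}/R$. By \eqref{grad}, $R^{1/2}\mu(R)$ decreases. Let $R_0$ be the least $R\ge2$ with $\mu(R)\le\delta$. For $\phi\ge R_0$ we have $\eps|f(\phi-i\phi)|^3\le C\mu(\phi)\phi\le C\delta\phi$. By Lemmas \ref{hsmall} and \ref{slow} there is a solution $P$ on $U_R+CR_0$, and it equals $e^{2i\theta}$ on the surface.

So, for $\phi\ge CR_0$, the function $\log D=2\Omega+\log P$ is holomorphic in the lower half of the disc $|w-\phi|<c\phi$. It has a bounded imaginary part and is real on the diameter. By Schwarz reflection, $|D'/D|\le C/\phi$ in the half-disc of half the radius. It follows that $|q'/q|\le C/\phi$. It also follows, with \eqref{grad}, that $\ell(\phi)\le C\phi\,\mu(\phi)$. By \eqref{ell},
$$
|\theta(\phi)|\le C\mu(\phi)\le C\delta\,(R_0/\phi)^{1/2},\qquad\phi\ge CR_0 .
$$
Together with $|\theta|\le\delta$ and \eqref{cauchy}, this gives $|\Omega_1(-R_0)|\le C\delta$. Then $\mu(R_0)\le2\eps/R_0<\delta$, so $R_0=2$. The lemma now follows from \eqref{grad}. \hfill$\square$

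\subsection{Surfaces of small slope}

Suppose that (i) is false. Then there is a sequence of waveless flows with $\eps\to0$ and $\delta\to0$. Increasing $\delta$ if necessary, we may assume that $\delta\ge\sqrt\eps$.

By Lemma \ref{normal} and \eqref{grad},
$$
|f/f_0|\le C\max(|w|,|w|^{-1})^{C\delta}\qquad\text{for }\arg w\le-\pi/4 .
$$
Since $3\sigma>1$, in this sector we have $\eps|f|^3\le C\eps|w|$ and $|h|\le C\eps$, outside a fixed neighborhood of the corner. Lemma \ref{hsmall} gives $|h|\le C\delta$ for $-\pi/4\le\arg w\le0$. Near the corner $\lambda\to1$, and \eqref{pole} holds uniformly. We can thus fix $K$ so that $|h|\le\eta_0$ on $U_L\cup U_R$ for all but finitely many flows of the sequence.

Let $P_L$ and $P_R$ be the solutions given by Lemma \ref{slow}. By Lemma \ref{ident}, both equal $e^{2i\theta}$ on the real interval common to $U_L$ and $U_R$. So they coincide on $U_L\cap U_R$, and in particular at $\zeta_1+2iK\eps$. But in the variable $Z$ they converge to $P_+$ and $P_-$, as in the proof of Lemma \ref{transport}. This contradicts Lemma \ref{jump} and proves (i).

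\subsection{Monotone surfaces}\label{sec54}

A flow with $-\pi/2\le\theta\le0$ on the surface is waveless. We show that $|\theta|\le C\eps^{1/4}$ there, which reduces (ii) to (i).

Let $\chi$ be a smooth probability density supported in $(1,2)$, and put
$$
k(u)=\frac1\pi\,\mathrm{p.v.}\!\int\frac{\chi(t)\,dt}{u-t}.
$$
The function $k$ is bounded, is positive for $u>2$, and has derivative $O((1+u^2)^{-1})$. By \eqref{cauchy}, for $x\ge0$ and $b>0$,
\begin{equation}\label{average}
\int\re\Omega_1(x+bt)\,\chi(t)\,dt=\frac1b\int_0^\infty\theta(s)\,k\Bigl(\frac{s-x}{b}\Bigr)ds .
\end{equation}

Take $x=0$ and $b=\phi$. The right side is bounded above, because $\theta\le0$. Since $q$ increases, $q(\phi)\le Cf_0(2\phi)$. With \eqref{ell} and $3\sigma>1$, this gives
\begin{equation}\label{L1}
\int_0^\phi|\theta|\,ds\le C\ell(\phi)\le C\eps\phi,\qquad\phi>0 .
\end{equation}

Next take $b=\sqrt\eps\,\phi$, and subtract \eqref{average} with $x=\phi-3b$ from \eqref{average} with $x=\phi$. By monotonicity and \eqref{L1},
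$$
\log\frac{q(\phi+b)}{q(\phi-b)}\le\frac{Cb}{\phi}+C\int_0^\infty\frac{b\,|\theta(s)|\,ds}{b^2+(s-\phi)^2}\le C\sqrt\eps .
$$
As $\ell(\phi)<b$, equation \eqref{ell} shows that the mean of $|\theta|$ over the interval $|s-\phi|<\ell(\phi)/20$ is at most $C\sqrt\eps$. By \eqref{local}, $|\theta'|\le C/\ell(\phi)$ on this interval. Hence $|\theta(\phi)|\le C\eps^{1/4}$, and Theorem \ref{nonexist} is proved.

\section{Conclusions and remarks}\label{sec6}

\subsection{The hulls in the physical plane}

Reversing the velocity changes neither the streamlines nor the pressure. So the two theorems apply to bows as well.

\begin{corollary}
At every sufficiently small $\eps$ there is a polygonal bow with a vertical face that advances steadily without a splash, the water rising monotonically from its undisturbed level to a stagnation point on the face. Two corners suffice for this, and the rectangular bow has no such flow.
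\end{corollary}

\begin{remark}
By \eqref{om1}, the hulls of Theorem \ref{exist} converge, as $\eps\to0$, to the hull of the flow $f_0$ with $a=a_0$, $\sigma_1=1/6$, $\sigma_2=1/3$. Its draft is $\pi(a_0+2)/6$. The Froude number $F$ based on the draft therefore satisfies
$$
F^2\sim\frac{6\eps}{\pi(a_0+2)}.
$$
As $a_0$ runs over $(0,1)$, the ratio of the length of the chamfer to that of the face takes every positive value. Thus every vertical stern with a $60^\circ$ chamfer is a limit of waveless sterns.
\end{remark}

\begin{remark}
By \eqref{Psiest} and \eqref{newth}, the slope of the waveless surface is $\theta=-\eps f_0^2f_0'\,(1+O(\eps))$, uniformly on the whole surface. This is the first term of the classical low-speed series \cite{vst}.
\end{remark}

\begin{remark}
The angle of $60^\circ$ comes from the cube in \eqref{vars}. A side of this inclination becomes horizontal in the $\zeta$-plane, so its two ends have the same exponential weight in \eqref{dj}. The hull in Theorem \ref{exist} is adjusted to the speed. We do not claim that one hull is waveless for a range of speeds.
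\end{remark}

\subsection{A final remark}

Theorem \ref{nonexist} proves the conjecture of \cite{vt} at low speed, for faces steeper than $60^\circ$ and for surfaces that are monotone or of small slope. It does not cover faces with $\sigma\le1/3$, for which the set $U_L$ no longer lies in the image of the fluid. Nor does it cover speeds that are not small. These cases remain open.

\end{document}
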